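\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}

\begin{document}
\begin{center}
{\bf\LARGE A global Torelli theorem for the Milnor fibers of symplectic singularities}
\end{center}
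\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{abstract}
We prove that a conical symplectic variety admitting a projective symplectic resolution is determined by any single fiber of its universal Poisson deformation. More precisely, two such fibers are isomorphic as Poisson varieties if and only if there is a Poisson isomorphism of the cones which matches their periods. As applications, we show that a smooth affine symplectic variety has at most one conical symplectic degeneration, and we classify the fibers of adjoint quotients up to Poisson isomorphism.
\end{abstract}

\section{Introduction}

All varieties are complex unless another ground field is specified.

Symplectic singularities \cite{Bea} have been classified only in dimension two, so it is important to know which simpler objects suffice to recognize them. An ADE-singularity can be recognized from the central fiber of its minimal resolution, and also from its Milnor fiber. Yamagishi \cite{Y} carried the first method to dimension four. He showed that the singularities of Hilbert squares of ADE surfaces are determined by central fibers, and thereby identified them with Slodowy slices. In this paper we establish the second method in every dimension, for all conical symplectic varieties which have a projective symplectic resolution. By \cite{XZ}, being conical is no restriction on the formal germ of a symplectic singularity.

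Let $X$ be such a variety and $Y$ its resolution. By the work of Namikawa, $X$ has a universal Poisson deformation over $B=H^2(Y,\C)/W$, where $W$ is a finite group, and a point $b\in B$ is the period of the symplectic form on the fiber $X_b$. The general fibers are smooth, and we call them the {\em Milnor fibers} of $X$. They include semisimple coadjoint orbits, smooth affine quiver varieties and smooth Calogero--Moser spaces. The coordinate ring of $X_b$ has a filtration from which $X$ and $b$ are recovered. However, this filtration is not intrinsic: already for $\C^2$ it is moved by an infinite-dimensional group of Poisson automorphisms. Thus it is not clear that $X_b$ remembers $X$. For volume forms in place of symplectic forms it does not (Remark \ref{rem:sharp}).

Our main result is the following global Torelli theorem (Theorem \ref{thm:main}): {\em two fibers $X_b$ and $X'_{b'}$ are isomorphic as Poisson varieties if and only if there is a Poisson isomorphism $X\cong X'$ which carries $b$ to $b'$.} No compatibility with gradings or filtrations is assumed, and the fibers may be singular. We deduce this from a stronger statement: every Poisson isomorphism between two fibers deforms algebraically to one over any prescribed point of $B$ (Theorem \ref{thm:transport}).

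Isomorphisms which preserve the filtrations are described in \cite{Lo2}. Arbitrary Poisson isomorphisms between deformations of a Kleinian singularity of type $\mathbf{A}$ or $\mathbf{D}$ were computed by Castellan \cite{C}. In general the groupoid of such isomorphisms is the subject of \cite[Question 7.6]{Bel}, and our theorem determines its isomorphism classes when $X$ has a projective symplectic resolution. For Torelli-type theorems about hyperk\"ahler structures, see \cite{Kr} and \cite{Ko}.

Although the statement is commutative and over $\C$, the proof uses quantizations in characteristic $p$. Every fiber $X_b$, including the cone, appears as the center of a quantization $A_\nu$, and the parameters $\nu$ giving one fiber become Zariski dense as $p$ grows. An isomorphism $X_b\cong X'_{b'}$ gives a second filtration on these $A_\nu$. We lift it to characteristic zero, spread it out, and reduce it again at a parameter for which the center is the cone. The passage from quantizations to their centers modulo $p$ goes back to Tsuchimoto \cite{Ts} and Belov-Kanel--Kontsevich \cite{BKK}; see also \cite{BK2,Ti}. The opposite passage is harder, and was carried out for symplectomorphisms of affine space by Dodd \cite{D} by other means. We quantize only the filtration. Newton--Okounkov bodies show that the result is large enough, and the reduced trace restores what is lost.

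The paper is organized as follows. Section \ref{2} contains the facts on deformations and quantizations that we need. In Section \ref{3} we study centers and reduced traces in characteristic $p$. In Section \ref{4} we prove the main theorem, and in Section \ref{5} we apply it to nilpotent cones, Slodowy slices and Hilbert squares.

\section{Poisson deformations and quantizations}\label{2}

In this section we fix the setting. A {\em conical symplectic variety} is a symplectic variety $X=\Spec S$ with a grading $S=\bigoplus_{d\ge0}S_d$ such that $S_0=\C$ and the Poisson bracket has degree $-m<0$. We may assume that the degrees which occur generate $\Z$. We write $2n>0$ for the dimension, $\omega$ for the symplectic form, and $\Omega=\omega^n/n!$. We fix $d_0$ such that $S$ is generated in degrees $\le d_0$, and a homogeneous basis $\{g_j\}$ of $S_1\oplus\dots\oplus S_{d_0}$.

Until Section \ref{5} we assume that $X$ has a projective symplectic resolution $Y$. We denote by $X'$ a second such variety, and the objects attached to it carry a prime.

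\subsection{Poisson deformations}

The space $\h=H^2(Y,\C)$ has a basis consisting of classes of ample line bundles, and $H^1(Y,\C)=0$ (cf. \cite[\S2]{BPW}). A {\em filtered Poisson deformation} of $S$ is a non-negatively filtered Poisson algebra, whose bracket lowers degrees by $m$, together with an identification of its associated graded Poisson algebra with $S$.

\begin{thm}[\cite{N1,N2,N3}, see also {\cite[\S2]{Lo2}}]\label{thm:Nam}
There are a finite reflection group $W\subset GL(\h)$ and graded Poisson deformations $\Y\to\h$ of $Y$ and $\X\to B=\h/W$ of $X$, where $\h$ has weight $m$, with the following properties.

{\rm(1)} $\Y\to\h$ is topologically trivial. The fiber $Y_\lambda$ is a projective resolution of $X_{[\lambda]}$, and its symplectic form has class $\lambda$.

{\rm(2)} $\X$ is universal among graded Poisson deformations of $X$, and its completion over $0$ is the universal formal Poisson deformation. In particular, a filtered Poisson deformation of $S$ is isomorphic to $\C[X_b]$ for exactly one $b\in B$.
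\end{thm}

We fix homogeneous lifts of the $g_j$ to $\X$, and call their restrictions the {\em standard generators} of $\C[X_b]$.

Let $\varphi:X\to X'$ be a Poisson isomorphism, not necessarily graded. Then $Y$ is also a resolution of $X'$, so both $B$ and $B'$ are identified with $\h/W$. We denote the resulting isomorphism by $\varphi_*:B\to B'$. Its completion at $0$ is the isomorphism which $\varphi$ induces between the formal universal bases.

A {\em family of Poisson isomorphisms} over $T$ consists of morphisms $\beta:T\to B$, $\beta':T\to B'$ and a Poisson isomorphism $\Phi:\beta^*\X\to\beta'^*\X'$ over $T$.

\begin{lem}\label{lem:family}
Suppose that $T$ is an irreducible variety and $\beta(t_0)=0$. Then $\beta'(t_0)=0$ and $\beta'=(\Phi_{t_0})_*\circ\beta$.
\end{lem}

\begin{proof}
Write $\beta'(t_0)=[\lambda]$. Then $Y$ and $Y'_\lambda$ are resolutions of the same symplectic variety. The form on $Y$ is exact because it has positive weight. Pull-back to a common resolution is injective on cohomology, so $\lambda=0$. By formal universality, the second equality holds on the completion of $T$ at $t_0$, and hence on $T$.
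\end{proof}

\subsection{Quantizations}

Let $\A$ be the algebra of $\C^*$-finite global sections of the canonical quantization of $\Y/\h$; see \cite{BK1}, \cite[\S2]{Lo1} and \cite[\S3]{BPW}. It is a graded algebra, free over $\C[\h,\hbar]$ with $\deg\hbar=m$, and $\A/\hbar\A=\C[\X\times_B\h]$. Its fiber $A_{\nu,\hbar}$ at a point is a filtered algebra with associated graded algebra $S$. We put $A_\nu=A_{\nu,1}$, and write $\deg$ for the degree with respect to this filtration.

An ample line bundle $L$ with class $\chi$ extends to $\Y$ and quantizes to a bimodule \cite[\S5.1]{BPW}. Since $L$ has no higher cohomology, its sections form a finitely generated graded bimodule $\A_\chi$, free over $\C[\h,\hbar]$. The fiber at $(\nu,1)$ is a filtered $A_{\nu+\chi}$-$A_\nu$-bimodule with associated graded module $H^0(Y,L)$.

The next lemma is a variant of the well-known description of the open attracting set as a cotangent bundle.

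\begin{lem}\label{lem:cell}
There are a smooth affine variety $N$ with \'etale coordinates $x_1,\dots,x_n$, a non-negative grading on $\D=D_\hbar(N)\otimes\C[\h]$ for which the $x_i$ and $y_i=\hbar\,\partial/\partial x_i$ are homogeneous, and a graded homomorphism $\A\to\D$ of $\C[\h,\hbar]$-algebras whose reduction modulo $\hbar$ comes from an open immersion $T^*N\times\h\to\Y$.
\end{lem}

\begin{proof}
Take the component of the $\C^*$-fixed locus of $Y$ whose attracting set is open, and a small affine open subset $V$ of it with \'etale coordinates $x_1,\dots,x_d$. The attracting set of $V$ in $\Y$ is open and equivariantly isomorphic to $V\times\C^{2n-d}\times\h$. The symplectic form pairs the weights $a$ and $m-a$. So $\C^{2n-d}$ has $d$ coordinates of weight $m$, and further coordinates $e$ whose weights lie strictly between $0$ and $m$.

For $V$ small, the line bundles spanning $\h$ are trivial on this set. Hence the relative symplectic form is $d\theta$ with $\theta$ of weight $m$. Modulo exact forms, $\theta=\sum_{i\le d}y_i\,dx_i+\theta_e$, where $\theta_e$ is a combination of the $de$ with coefficients in $\C[V][e]$. By non-degeneracy the $y_i$ can be taken as the coordinates of weight $m$, and $d\theta_e$ gives a family over $V$ of homogeneous symplectic forms in the variables $e$. After shrinking $V$, the graded Darboux theorem gives homogeneous coordinates in which $\theta_e=\sum_{i>d}y_i\,dx_i$ modulo exact forms and $dx_1,\dots,dx_d$. Absorbing the latter terms into $y_1,\dots,y_d$, we identify the attracting set with $T^*N\times\h$, where $N=V\times\C^{n-d}$.

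On this set both the canonical quantization and the one defined by $\D$ have period zero. So they are isomorphic as graded quantizations (\cite{BK1}, \cite[\S\S2.2, 2.3]{Lo1}). Taking $\C^*$-finite sections gives the claim.
\end{proof}

\subsection{Reduction modulo $p$}\label{2.3}

The varieties, algebras, maps and bimodules above (with $\chi$ in a fixed basis) are defined over a finitely generated ring $\Lambda\subset\C$, smooth over $\Z$. We enlarge $\Lambda$ finitely many times, so that freeness, normality and the other properties we use hold in every fiber. The letter $k$ denotes $\overline{\mathbb{F}}_p$ together with a homomorphism $\Lambda\to k$. We may assume that $p$ is large.

The universal property survives in the following form. A filtered Poisson deformation of $S$ over a $\Lambda$-algebra, with chosen lifts of the $g_j$, is given by finitely many structure constants for its relations and brackets. These satisfy polynomial equations which define a positively graded scheme of finite type. Over $\C$ the tautological family on this scheme is a pull-back of $\X$ by Theorem \ref{thm:Nam}, and we spread out this identification. Thus {\em a filtered Poisson deformation over any $\Lambda$-algebra is a pull-back of $\X$}. The classifying map does not depend on the lifts. We normalize the identification so that it is the identity for $\X$ itself with its standard generators.

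\section{Centers of quantizations in positive characteristic}\label{3}

In this section we show that every fiber $X_b$ is the center of some quantization modulo $p$. We also compute the leading terms of the reduced trace and of the bracket on the center.

A {\em degree function} on a domain $A$ is a map $w:A\setminus\{0\}\to\Z$, zero on scalars, such that $-w$ is a valuation. It extends to the skew field of fractions. We write $\sigma(a)\in\gr_wA$ for the {\em symbol} of $a$. If $A$ is the reduction of a flat algebra over the Witt vectors $W_2(k)$, its center has the Poisson bracket
\begin{equation}\label{eq:bracket}
\{z_1,z_2\}=-\tfrac1p[\tilde z_1,\tilde z_2],
\end{equation}
where $\tilde z_i$ are any lifts \cite{BKK}. For a commutative $k$-algebra $Z$, let $Z^\flat$ be the same ring with scalars acting through their $p$-th powers. If all symbols of $Z$ are $p$-th powers, then in $Z^\flat$ we divide degrees by $p$ and replace symbols by their $p$-th roots.

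Let $K$ be the graded field obtained from $S_k$ by inverting all nonzero homogeneous elements. It has rank $p^{2n}$ over its Poisson center $K^p$. The Cartier operator $\mathrm{C}$ defines a map $\tau$ on rational functions by $\mathrm{C}(f\Omega)=\tau(f)\Omega$. It sends degree $p(d+nm)-nm$ to degree $d$. The exact $2n$-forms are spanned by the forms $\{f,g\}\Omega$, so the kernel of $\tau$ on $K$ is $\{K,K\}$.

\begin{lem}\label{lem:Hara}
Let $G\subset S$ be a finitely generated subalgebra with the same fraction field. Let $M$ be the $G$-module of rational functions $f$ such that $f\Omega$ is regular on a resolution of $\Spec G$. Then, for a suitable model, $M_k\subset\tau(G_k)$ in every reduction. In particular $\tau(S_k)=S_k$.
\end{lem}

\begin{proof}
We use Hara's theorem \cite[\S3]{H}: if $H$ is a relatively ample $\mathbb{Q}$-divisor with simple normal crossing support on a projective resolution $V$ of an affine variety, then the Cartier operator $H^0(K_V+\lceil pH\rceil)\to H^0(K_V+\lceil H\rceil)$ is surjective in every reduction of a suitable model.

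Choose $0\ne c\in G$ with $cM\subset G$. Choose $V$ with an effective divisor $F\ge\mathrm{div}(c)$ such that $F$ has simple normal crossing support and $-F$ is relatively ample. Put $H=-\epsilon F$ with $\epsilon>0$ small. Then $\lceil H\rceil=0$, and $H^0(K_V+\lceil pH\rceil)\subset cM_k\Omega\subset G_k\Omega$ for large $p$. For $G=S$ we have $M=S$, since $X$ has rational singularities.
\end{proof}

\begin{prop}\label{prop:center}
Let $\nu\in\h(k)$. The skew field $Q_\nu=\Frac A_\nu$ has degree $p^n$, and the reduced traces and norms of elements of $A_\nu$ lie in its center $Z_\nu$. Moreover:

{\rm(1)} $\gr Z_\nu=S_k^p$, and the algebras $Z_\nu^\flat$ are the fibers of a filtered Poisson deformation of $S_k$ over $k[\h]^\flat$. Thus $Z^\flat_\nu\cong k[X_{\psi(\nu)}]$ for a point $\psi(\nu)\in B(k)$.

{\rm(2)} No fiber of $\psi:\h(k)\to B(k)$ is contained in the zero set of a nonzero polynomial of degree less than $p$. In particular $\psi$ is surjective.
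\end{prop}

\begin{proof}
The algebra $\D_k$ is free over its center $k[T^*N]^p[\h,\hbar]$ with basis $x^ay^b$, $0\le a_i,b_i<p$ \cite{BMR}. Let $\tilde\tau$ take the coefficient of $\prod x_i^{p-1}\prod y_i^{p-1}$. On normally ordered expressions $\tilde\tau$ is the map $f\mapsto\tau(f)^p$. For $\hbar\neq0$ the algebra is Azumaya of degree $p^n$, and computing traces on $k[x]/(x_i^p)$ gives
\begin{equation}\label{eq:trace}
\Trd=(-\hbar^{p-1})^n\,\tilde\tau .
\end{equation}
If $[\ell_1,\ell_2]=c$ is central, then
\begin{equation}\label{eq:wilson}
[\ell_1^p,\ell_2^p]\equiv p!\,c^p\equiv-p\,c^p\pmod{p^2}.
\end{equation}
So (\ref{eq:bracket}) is $\hbar^p$ times the standard bracket $\{f^p,g^p\}=\{f,g\}^p$ on the center. We use the standard bracket for all $\hbar$.

Let $\hbar\ne0$ and $A=A_{\nu,\hbar}$. Since $A\subset\D_{\nu,\hbar}$, the degree of $\Frac A$ is at most $p^n$. Since central elements have symbols in $K^p$, it is at least $p^n$. Hence $\Frac\D_{\nu,\hbar}$ is obtained from $\Frac A$ by extending the center, and their reduced traces agree. As $\gr A$ is a normal domain, $A$ is a maximal order \cite[5.1.6]{MR}. Therefore it contains its reduced traces and norms \cite[\S13.9]{MR}.

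(1) The map $\A_k\to\D_k$ is injective at the origin of $\h\times\mathbb{A}^1$. By the graded Nakayama lemma its cokernel is free over $k[\h,\hbar]$. So membership in $\A_k$ can be tested at the points with $\hbar\ne0$, and $\tilde\tau(\A_k)\subset\A_k$. By Lemma \ref{lem:Hara} there are homogeneous elements $z_\gamma\in\tilde\tau(\A_k)$ lifting a basis of $S_k^p$. At every point, the intersection of $A_{\nu,\hbar}$ with $k[T^*N]^p$ has symbols in $S_k\cap k[T^*N]^p=S_k^p$, so the $z_\gamma$ form a basis of it. Their span $\mathcal{Z}$ over $k[\h,\hbar]$ also has free cokernel in $\D_k$. The same test shows that $\mathcal{Z}$ contains $\tilde\tau(\A_k)$ and is closed under products and brackets. Thus $\mathcal{Z}^\flat$ is a graded Poisson deformation, and we restrict it to $\hbar=1$.

(2) Let $\Psi(\nu,\hbar)\in B(k)$ classify the fibers of $\mathcal{Z}^\flat$. The $p$-th powers of the coordinates of $\Psi$ are homogeneous polynomials. The fiber of $\mathcal{Z}$ at $(\nu,0)$ is $k[X_{[\nu]}]^p$, so $\Psi(\nu,0)=[\nu]$. Hence these polynomials and $\hbar$ vanish simultaneously only at the origin, and they define a finite surjective map. It follows that $\psi=\Psi(-,1)$ is surjective.

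Let $M$ be the fiber of $\A_\chi$ at $(\nu,1)$. Since $\gr M$ is torsion-free of rank one, $\mathrm{End}_{S_k}(\gr M)=S_k$. By induction on the degree, right multiplication by $z\in Z_\nu$ equals left multiplication by an element $z'\in Z_{\nu+\chi}$ with the same symbol. Modulo $p^2$, let $R_i$ and $L_i=R_i+p\nabla_i$ be the multiplications by lifts of $z_i$ and $z_i'$. Left and right multiplications commute, so
$$[L_1,L_2]=p[L_1,\nabla_2]=p[R_1,\nabla_2]=-[R_1,R_2].$$
Thus $z\mapsto z'$ is an isomorphism of filtered Poisson deformations, and $\psi(\nu+\chi)=\psi(\nu)$. So every fiber of $\psi$ contains a translate of $\mathbb{F}_p^{\dim\h}$, which proves (2).
\end{proof}

We shall need the leading terms of (\ref{eq:trace}) and (\ref{eq:wilson}) for filtrations which do not come from differential operators.

\begin{lem}\label{lem:local}
Let $\tilde E$ be a complete $\Z$-filtered $W_2(k)$-algebra with $\gr\tilde E=S_{W_2(k)}[1/s]$, where $s$ is homogeneous and $\{s\neq0\}$ is smooth. Assume that the commutator lowers degrees by $m$ and induces the Poisson bracket. Let $w$ be the degree function of $E=\tilde E/p$. Let $A\subset E$ be a subalgebra such that $Q=\Frac A$ has degree $p^n$, $\Trd(A)\subset A$, $s\in\gr A$ and $(\gr A)[1/s]=\gr E$. Then:

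{\rm(1)} The symbols of central elements of $A$ are $p$-th powers.

{\rm(2)} If $a\in A$ and $\tau(\sigma(a))\ne0$, then $\sigma(\Trd a)=(-1)^n\tau(\sigma(a))^p$.

{\rm(3)} If $z_1,z_2\in A$ are central with symbols $f_1^p,f_2^p$, then $w(\{z_1,z_2\})\le w(z_1)+w(z_2)-pm$, and the component in this degree is $\{f_1,f_2\}^p$.
\end{lem}

\begin{proof}
Central elements of $A$ are central in $E$, because $A$ and the inverse of a lift of $s$ generate a dense subalgebra. Let $C$ be the center of $Q$. We have $\gr Q=K$ and $\gr C\subset K^p$, which gives (1). Comparing ranks, we get $\gr C=K^p$. Lifts of a homogeneous basis of $K$ over $K^p$ therefore form a $C$-basis of $Q$ in which degrees are computed termwise. So $j=\min_a(w(a)-w(\Trd a))$ exists, and $\Trd$ has a nonzero $K^p$-linear leading term $K\to K^p$ of degree $-j$. It kills $\{K,K\}$, since $\Trd$ kills commutators. Hence it is $f\mapsto g\,\tau(f)^p$ for some $g\in K^p$. For (2) we must show that $g=(-1)^n$.

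Consider the Rees algebra $\mathcal{E}=\bigoplus_d E_{\le d}\,t^d$, and denote reduction modulo $t$ by a bar. Let $x$ be a general point of $\{s\ne0\}$. Choose $a_1,\dots,a_{2n}\in A$ whose symbols are \'etale coordinates at $x$, and put $\xi_i=a_it^{w(a_i)}-\sigma(a_i)(x)$. The completion of $\mathcal{E}$ at $x$ consists of series in $t$ and ordered monomials in the $\xi_i$. Give $\xi_i$ weight $m$ and $t$ weight $2$. The algebra of initial forms (terms of lowest weight) is the Weyl algebra over $k[t]$ with relations
$$[\xi_i,\xi_l]=\{\bar\xi_i,\bar\xi_l\}(x)\,t^m .$$
So the lowest weight is a valuation on $Q(t)$. The monomials in the $\xi_i$ with exponents less than $p$ are independent over the center of the Weyl algebra. Hence they form a $C(t)$-basis of $Q(t)$ in which this valuation is computed termwise. It follows that characteristic polynomials of left multiplications, and so reduced traces, are compatible with initial forms.

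Apply this to $a=\prod\xi_i^{p-1}$. By (\ref{eq:trace}) for the Weyl algebra, the initial form of $\Trd a$ is $(-1)^n\tau(\bar a)^p(x)\,t^{mn(p-1)}\neq0$. By the definition of $g$ it is also $g(x)\,\tau(\bar a)^p(x)\,t^j$. Thus $g(x)=(-1)^n$, and (2) follows.

For (3), note that the initial form of a central element lies in $k[\xi_1^p,\dots,\xi_{2n}^p,t]$. After subtracting a polynomial in $t$, the element $z_it^{w(z_i)}$ therefore has weight $\ge pm$, and its component of weight $pm$ is the $p$-th power of the linear form $d_xf_i$. Choose lifts to $W_2(k)$ with the same property and use (\ref{eq:wilson}). Then $u=\{z_1,z_2\}t^{w(z_1)+w(z_2)}\in\mathcal{E}$ has weight $\ge2pm$, with component $\{f_1,f_2\}(x)^p\,t^{pm}$ in weight $2pm$. As $x$ is general, $u$ is divisible by $t^{pm}$ and the quotient reduces to $\{f_1,f_2\}^p$ modulo $t$.
\end{proof}

\section{Isomorphisms between fibers}\label{4}

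In this section we prove the main theorem. We fix a Poisson isomorphism $\varphi:X_b\to X'_{b'}$ and a point $c\in B$, all defined over $\Lambda$. The coordinate ring of $X_b$ has two degree functions: its own, and the one induced by $\varphi$. Choose $D\geq1$ such that each is at most $D$ times the other. This can be checked on generators, so it holds in every reduction.

Choose homomorphisms $\Lambda\to k_i=\overline{\mathbb{F}}_{p_i}$ $(i\in\mathbb{N})$ such that each nonzero element of $\Lambda$ has nonzero image for large $i$. We fix a non-principal ultrafilter on $\mathbb{N}$, to which the words {\em almost all $i$} refer. The ultraproduct of the $k_i$ is an algebraically closed field containing $\Lambda$, of the cardinality of the continuum. We identify it with $\C$ over $\Lambda$. Then every finitely generated $\Lambda$-algebra $R\subset\C$ comes with homomorphisms $r_i:R\to k_i$ for almost all $i$.

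Choose $\nu_i\in\h(k_i)$ and $\nu'_i\in\h'(k_i)$ with $\psi(\nu_i)=b$ and $\psi'(\nu_i')=b'$. There are only countably many polynomials over $\Lambda$. By Proposition \ref{prop:center}(2) we can arrange that each nonzero one vanishes at only finitely many $\nu_i$. Then the coordinates of $\nu=(\nu_i)\in\h(\C)$ are {\em algebraically independent over $\Lambda$}. We put $A=A_\nu$. Its elements are represented by sequences $a_i\in A_{\nu_i}$ of bounded degree.

\subsection{Quantization of the second filtration}

\begin{lem}\label{lem:Brauer}
For almost all $i$ there is an isomorphism $Q_{\nu_i}\cong Q'_{\nu'_i}$ which induces $\varphi$ on the centers.
\end{lem}

\begin{proof}
For a function field $F$ over $k$ there is an additive map $\delta:\Omega^1_F\to\mathrm{Br}(F)[p]$ sending $f\,dg$ to the class of the algebra with relations $[y,x]=1$, $x^p=g$, $y^p=f$ (\cite[\S9.2]{GS}, \cite[\S4.2]{OV}). It is a connecting map in Galois cohomology, so for a finite separable extension it takes traces to corestrictions. It kills $dg$, and also $\lambda\,dg/g$ for $\lambda\in k$, since $u^p-u=\lambda$ is solvable in $k$.

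The proof of Proposition \ref{prop:center} gives Poisson embeddings
$$\iota_i:k_i[X_b]=Z_{\nu_i}^\flat\to k_i[T^*N].$$
Over $k_i(T^*N)$ the class of $Q_{\nu_i}$ becomes $\delta(\theta)$, where $\theta=\sum y_j\,dx_j$. We claim that the $\iota_i$ have a limit. The lifts of the $g_j$ are of the form $\tilde\tau(a)$ with $\deg a\le p_i(d_0+nm)$. Such an $a$ is a combination of words of length $O(p_i)$ in fixed generators of $\A$. So its order as a differential operator is $O(p_i)$, and so are the pole orders of its coefficients on a fixed smooth compactification of $N$. The map $\tau$ divides these orders by $p_i$, up to a bounded error. Hence the images of the standard generators lie in the reduction of a fixed finitely generated $\Lambda$-module, which proves the claim.

The limit is a Poisson homomorphism $\C[X_b]\to\C[T^*N]$. It is injective, as one sees on leading terms. Let $d$ be the degree of the extension of function fields, and put $\theta_0=\mathrm{Tr}(\theta)/d$. This is a rational 1-form on $X_b$ with $d\theta_0=\omega$. Corestriction shows that $[Q_{\nu_i}]=\delta(\theta_0)$ for almost all $i$. In the same way $[Q'_{\nu'_i}]=\delta(\theta'_0)$, where $d\theta_0'=\omega'$.

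The form $\theta_0-\varphi^*\theta'_0$ is closed. By Theorem \ref{thm:Nam}(1), a smooth projective model of $X_b$ has first Betti number zero. So this form equals $df+\sum\lambda_l\,df_l/f_l$ with $\lambda_l\in\C$ and rational functions $f,f_l$, and $\delta$ kills its reductions. Division algebras with the same Brauer class are isomorphic.
\end{proof}

Let $w_i$ be the degree function on $Q_{\nu_i}$ obtained from that of $Q'_{\nu'_i}$. From now on $\sigma$ denotes symbols for $w_i$ and for the degree functions derived from it. By Wedderburn's factorization theorem $\Nrd a$ is a product of $p_i^n$ conjugates of $a$. The associated graded rings are commutative, so
\begin{equation}\label{eq:norm}
\sigma(\Nrd a)=\sigma(a)^{p_i^n},\qquad\deg\Nrd a=p_i^n\deg a .
\end{equation}
For $a\in A_{\nu_i}$ the norm lies in $Z_{\nu_i}=Z'_{\nu'_i}$. Since $S'_{k_i}$ is normal, we obtain
$$\sigma(a)\in S'_{k_i},\qquad D^{-1}\deg a\le w_i(a)\le D\deg a .$$
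Therefore the $w_i$ define a degree function $w$ on $A$ which satisfies the same inequalities. Its associated graded algebra $G=\gr_wA$ is a graded subalgebra of $S'$, and the commutator induces the bracket of $S'$.

We do not claim that $G=S'$, or even that $G$ is finitely generated. We measure its size by convex bodies. Write the graded fraction field of $S'$ as $K_0[t^{\pm1}]$ with $\deg t=1$. An admissible flag on a smooth projective model of $K_0$ gives a valuation $v:K_0^*\to\Z^{2n-1}$ \cite{LM}. We put $\val(ft^d)=(d,v(f))\in\Z^{2n}$ and $\val(a)=\val(\sigma(a))$. On a finite-dimensional subspace the number of values of $\val$ equals the dimension. A divisorial valuation $u$ of $\C(X')$ restricts on $K_0$ to a (possibly zero) multiple of a divisorial valuation. So, for a suitable flag, $u$ is a linear function of $\val$ on homogeneous elements.

For a graded algebra put $\vol G=\lim_d\dim G_{\le d}/d^{2n}$. Let $\Delta(A)$ be the closure of $\{\val(a)/d\mid a\neq0,\ \deg a\le d\}$. We use the same notation for any algebra, over $\C$ or $k$, with a filtration whose Hilbert function is that of $S$ and a degree function with symbols in the graded fraction field of $S'$.

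\begin{lem}\label{lem:convex}
Let $A_1$ be such an algebra, and assume that $\val(A_1)$ generates $\Z^{2n}$. Then $\Delta(A_1)$ is a convex body of volume $\vol S$. For each neighborhood $U$ of $\Delta(A_1)$ there is a finite set $\Sigma\subset A_1$ with the following property: if another such algebra $A_2$ contains elements with the same $\deg$ and $\val$ as those of $\Sigma$, then $\Delta(A_2)\subset U$.
\end{lem}

\begin{proof}
The first claim is the volume formula for graded semigroups (\cite[\S2.1]{LM}, \cite[\S1]{KK}). The convex set is bounded because it has interior points and finite volume. For the second claim we may assume that $U$ is bounded and open. By compactness, adding a boundary point of $U$ to $\Delta(A_1)$ increases the volume of the convex hull by at least a fixed $\epsilon>0$. Choose $\Sigma\ni1$ whose values generate $\Z^{2n}$ and whose points span a polytope sufficiently close to $\Delta(A_1)$. Any convex set which contains this polytope and is not contained in $U$ then has volume greater than $\vol S$.
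\end{proof}

\begin{prop}\label{prop:full}
For every flag, $\val(G)$ generates $\Z^{2n}$ and spans the same closed convex cone as $\val(S')$.
\end{prop}

\begin{proof}
Let $\Delta=\Delta(\C[X_b])$, where symbols are defined through $\varphi$. It spans the same closed cone as $\val(S')$. By Lemma \ref{lem:convex}, any neighborhood of $\Delta$ contains $\Delta(k_i[X_b])$ for almost all $i$. Let $a=(a_i)\in A$ with $\deg a\le d$. By (\ref{eq:norm}), the point $\val(a)/d=\val(a_i)/d$ lies in $\Delta(k_i[X_b])$ for almost all $i$. Hence $\val(A_{\le d})\subset d\Delta\cap\Z^{2n}$. Both sets have asymptotically $(\vol S)\,d^{2n}$ elements. So $\val(A)$ generates $\Z^{2n}$ and $\Delta(A)=\Delta$.
\end{proof}

\subsection{An integral model}

The degree function $w$ is defined by infinitely many data. We now show that it nevertheless has a model over a finitely generated ring. For $\nu\in\h(R)$ let $A_R$ be the corresponding base change of $\A$, and for a point $r:R\to k$ put $A_r=A_R\otimes k$.

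\begin{prop}\label{prop:model}
There are a finitely generated $\Lambda$-algebra $R\subset\C$, a homogeneous $s\in S'_R$ with $\{s\ne0\}$ smooth over $R$, and a complete filtered $R$-algebra $E\supset A_R$ inducing $w$, such that $\gr E=S'_R[1/s]$. For every point $r:R\to k$ it induces a degree function $w_r$ on $A_r$ with $s\in\gr_{w_r} A_r$ and $(\gr_{w_r} A_r)[1/s]=S'_k[1/s]$. For almost all $i$ we have $w_{r_i}=w_i$, with the same symbols.
\end{prop}

\begin{proof}
By Proposition \ref{prop:full} there are $a_1,\dots,a_q\in A$ of positive degree whose symbols generate a subalgebra $G_0$ with
$$\vol G_0>\tfrac12\vol S'.$$
We include a fixed set of generators of $\A$ among them. The algebra $G_0$ has the same fraction field as $S'$, for otherwise $S'$ would contain $G_0\oplus G_0f$ for some $f$.

Grade the free algebra $\C\langle\mathsf{x}_1,\dots,\mathsf{x}_q\rangle$ by $\deg\mathsf{x}_j=w(a_j)$. Let $H$ be the associated graded algebra of $A$ for the filtration induced by $\mathsf{x}_j\mapsto a_j$. It need not be commutative, but $\dim H_{\le d}\le\dim S'_{\le d}$, and it surjects onto $G_0$. The kernel $J$ satisfies
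$$\limsup_d\,\dim J_{\le d}/d^{2n}\le\vol S'-\vol G_0<\vol G_0 .$$
The graded $G_0$-module $J/(J^2+[H,J])$ is therefore a torsion module. It is generated by the classes of finitely many homogeneous defining relations $\rho_l$ of $G_0$ in the free algebra. Choose a nonzero homogeneous $s\in G_0$ which kills this module and for which $G_0[1/s]=S'[1/s]$ is smooth. Let $\tilde s$ be a homogeneous lift of $s$ to the free algebra. Choose $R$ over which all these data, including the finitely many identities expressing that $s$ kills the $\rho_l$, are defined.

Put $P=R\langle\mathsf{x}_1,\dots,\mathsf{x}_q,\mathsf{y}\rangle$ with $\deg\mathsf{y}=-\deg s$. Let $\mathfrak{k}$ be the ideal generated by $\mathsf{y}\tilde s-1$, $\tilde s\mathsf{y}-1$ and the kernel of $R\langle\mathsf{x}\rangle\to A_R$. The kernel $I$ of $P\to S'_R[1/s]$ is generated by the $\rho_l$, $\mathsf{y}\tilde s-1$ and $\tilde s\mathsf{y}-1$. Put $I_1=I$, and let $I_{j+1}$ be the ideal generated by $I\,I_j$ and $[P,I_j]$. We claim that
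\begin{equation}\label{eq:rewrite}
I\cap P_d\ \subset\ (I_j\cap P_d)+P_{<d}+\mathfrak{k}\qquad\text{for all }d\text{ and }j.
\end{equation}
Multiplying the above identities by $\mathsf{y}$ gives this for $j=2$ on the generators of $I$, and hence on $I$. Substituting into the definition of $I_j$, we get inductively $I_j\cap P_d\subset(I_{j+1}\cap P_d)+P_{<d}+\mathfrak{k}$, and the claim follows.

Suppose that $P/\mathfrak{k}$ maps to a domain with a degree function whose associated graded ring is commutative, and that the images of the $\mathsf{x}_j$ have the prescribed degrees and symbols. Then the image of $I_j\cap P_d$ has degree $\le d-j$. So (\ref{eq:rewrite}) has the following consequence.
\begin{itemize}
\item[$(*)$] An element of $P_{\le d}$ whose component of degree $d$ lies in $I$ can be replaced by an element of $P_{<d}$, with an error of arbitrarily small degree under all such maps simultaneously.
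\end{itemize}

Let $E_{\le d}$ be the closure of the image of $P_{\le d}$ in the completion of $\Frac A$ with respect to $w$, and let $E$ be the union of these. Taking symbols maps $E_{\le d}$ onto $S'_R[1/s]_d$, and by $(*)$ the kernel is $E_{\le d-1}$. Thus $\gr E=S'_R[1/s]$.

This ring is flat over $R$, so the completed base change $E_r$ has associated graded ring $S'_k[1/s]$. The image of $A_r\to E_r$ contains $2n$ elements with algebraically independent symbols. A proper quotient of the Noetherian domain $A_r$ has Gelfand--Kirillov dimension less than $2n$, so the map is injective. This defines $w_r$.

For almost all $i$, statement $(*)$ applies to the maps from $P\otimes k_i$ to both $(Q_{\nu_i},w_i)$ and $E_{r_i}$. Represent $0\ne a\in A_{\nu_i}$ by an element of $P\otimes k_i$. Apply $(*)$ repeatedly, with errors of degree less than both $w_i(a)$ and $w_{r_i}(a)$. The process stops at an element whose top component is not in $I\otimes k_i$, and this component gives the symbol of $a$ for both degree functions.
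\end{proof}

The construction is compatible with enlarging $R$. So, for any finite set of elements of $A$, we may assume that their degrees, symbols and values of $\val$ are preserved at every point $r$. We also assume that $R$ is smooth over $\Z$. Then every $r$ lifts to $W_2(k)$, and Lemma \ref{lem:local} (for $X'$) applies to $A_r\subset E_r$.

\subsection{Return to the center}

We put $\alpha=nm'$, the weight of $\Omega'$.

\begin{lem}\label{lem:lct}
There is a finitely generated graded algebra $G_1$ with $G_0\subset G_1\subset G$ such that all the forms $g_j'\Omega'$ are regular on a resolution of $\Spec G_1$.
\end{lem}

\begin{proof}
Let $\mathfrak{a}_d\subset S'$ be the ideal generated by the part of $G$ of degree $d$. Let $u$ be a divisorial valuation centered on $X'\setminus\{0\}$. Some homogeneous element of $S'$ of positive degree has value $0$. Proposition \ref{prop:full}, for a flag adapted to $u$, then gives $\inf_d u(\mathfrak{a}_d)/d=0$. Write $\mathsf{A}(u)$ for the log discrepancy. On the log terminal variety $X'\setminus\{0\}$ we have, by \cite[Lemma 1.7]{BJ},
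$$\sup_d\, d\cdot\lct(\mathfrak{a}_d)=\inf_u\frac{\mathsf{A}(u)}{\inf_d u(\mathfrak{a}_d)/d}=\infty .$$
Choose $d$ with $d\cdot\lct(\mathfrak{a}_d)>d'_0+\alpha$. Let $G_1$ be generated by $G_0$ and the part of $G$ of degree $d$.

On an equivariant resolution of $\Spec G_1$, a pole of $g'_j\Omega'$ would be an invariant divisor. Let $u$ be the valuation of an invariant prime divisor, and put $\mathsf{A}(u)=1+\mathrm{ord}_u\Omega'$. We must show that $u(g'_j)+\mathsf{A}(u)>0$. Let $\gamma=\max_j(-u(g'_j)/\deg g'_j)$. If $\gamma\le0$, then $u$ is centered on $X'$ and the claim is clear.

If $\gamma>0$, define an invariant valuation $u'$ by $u'(f)=u(f)+\gamma\deg f$ on homogeneous elements. It is centered on $X'\setminus\{0\}$, and $u'(\mathfrak{a}_d)\ge\gamma d$ because $u\geq 0$ on $G_1$. So it is a positive multiple of a divisorial valuation, and $\mathsf{A}(u')>\gamma(d'_0+\alpha)$. Writing $\Omega'=t^\alpha\,\eta\wedge dt/t$ with $\eta$ a form over $K_0$, we see that $\mathsf{A}(u')=\mathsf{A}(u)+\gamma\alpha$. Therefore $u(g'_j)+\mathsf{A}(u)\ge-\gamma d'_0+\mathsf{A}(u')-\gamma\alpha>0$.
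\end{proof}

Put $D_1=D(d'_0+\alpha)$, and let $Z_r$ be the center of $A_r$.

\begin{prop}\label{prop:return}
After enlarging $R$, the following holds at every point $r:R\to k$. With the degree function $w_r$, the algebra $Z_r^\flat$ is a filtered Poisson deformation of $S'_k$. Moreover $D_1^{-1}\deg\le w_r\le D\deg$ on it.
\end{prop}

\begin{proof}
We have $w_r\le D\deg$ on $A_r$, since this holds on generators. By Lemmas \ref{lem:lct} and \ref{lem:Hara} we may assume that, at every $r$, we have $g'_j=\tau(f_j)$ for some $f_j\in(G_1)_k$ of degree $p(\deg g_j'+\alpha)-\alpha$. Write $f_j$ as a homogeneous polynomial in the generators of $G_1$, and substitute the reductions of their lifts to $A$. This gives $\hat f_j\in A_r$ with symbol $f_j$ and $\deg\hat f_j\le pD_1$. Put
$$z_j=(-1)^n\Trd\hat f_j .$$
In $Z_r^\flat$ this element has symbol $g'_j$ by Lemma \ref{lem:local}(2), and $\deg z_j\le D_1$ by (\ref{eq:trace}).

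Choose $L\ge Dd_0$ such that the relations among the $g'_j$ are generated in degrees $\le L$. For each prime divisor $F\subset\{s=0\}$ of $X'$, choose a flag for which $\mathrm{ord}_F$ is a linear function $\ell_F$ of $\val$. Since $G\subset S'$, we have $\ell_F\ge0$ on $\Delta(A)$. By Lemma \ref{lem:convex}, after enlarging $R$ we have $\ell_F>-1/(D_1L)$ on $\Delta(A_r)$ for every $r$. Now let $z\in Z_r^\flat$ with $\deg z\le D_1L$. Its symbol lies in $S'_k[1/s]$ and has order greater than $-1$ along each $F$. So it lies in $S'_k$.

Suppose in addition that $w_r(z)\le L$. We can lower $w_r(z)$ by subtracting a polynomial in the $z_j$ of weighted degree $w_r(z)$, and the bound $\deg z\le D_1L$ is preserved. Repeating this, we find that $z$ is a polynomial in the $z_j$ of weighted degree $\le w_r(z)$. This applies to the generators of $Z_r^\flat$, which have $\deg\le d_0$. It also applies to the elements obtained by substituting the $z_j$ into the defining relations of $S'_k$. Hence the $z_j$ generate $Z_r^\flat$ and every relation among their symbols lifts. This means that $\gr_{w_r}Z_r^\flat=S'_k$, and it gives $\deg\le D_1w_r$. The claim about the bracket is Lemma \ref{lem:local}(3).
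\end{proof}

\begin{thm}\label{thm:transport}
Let $X$ and $X'$ be conical symplectic varieties admitting projective symplectic resolutions. Let $\varphi:X_b\to X'_{b'}$ be a Poisson isomorphism and $c\in B$ any point. Then there is a family of Poisson isomorphisms $(\beta,\beta',\Phi)$ over an irreducible variety which has $\varphi$ as a member and for which $c$ lies in the image of $\beta$.
\end{thm}

\begin{proof}
Enlarging $\Lambda$ by algebraic elements, and $R$ accordingly, we may assume that the fibers of $\Spec R\to\Spec\Lambda$ are geometrically integral. By the choice of $\nu$, the map $\Spec R\to\h_\Lambda$ is dominant. So its image contains the complement of a fixed hypersurface. Let $T=\Spec(R\otimes_\Lambda k_i)$. For almost all $i$, this irreducible variety contains the point $r_i$. By Proposition \ref{prop:center}(2) it also contains a point $r$ with $\psi(\nu(r))=c$.

By Proposition \ref{prop:center}(1) the centers form a filtered Poisson deformation $\mathcal{Z}_T^\flat$ of $S$ over $T^\flat$. We next construct the $z_j$ in this family. For $0<d\le d'_0$, extend $f\mapsto\tau(f)^{p_i}$ to a $k_i[T]$-linear map from the appropriate graded piece of the model of $G_1$ to $(S'_d)^{p_i}\otimes k_i[T]$. It is surjective at every closed point, hence surjective. So the elements $z_j$ of the preceding proof can be chosen as sections of $\mathcal{Z}_T^\flat$.

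The monomials in the $z_j$ which correspond to a monomial basis of $S'$ form a basis of each fiber. Since $T$ is reduced and the two degrees are uniformly comparable, they form a basis over $T^\flat$. By Proposition \ref{prop:return}, they make $\mathcal{Z}_T^\flat$ a filtered Poisson deformation of $S'$ as well. At $r_i$ this second filtration is the one induced by $\varphi$, by Proposition \ref{prop:model}. Adding terms of lower degree to the $z_j$, we may assume that at $r_i$ they are the pull-backs of the standard generators of $X'_{b'}$. By Subsection \ref{2.3}, we obtain a family of Poisson isomorphisms over $T^\flat$ which contains the reduction of $\varphi$ and a member over $c$.

The Poisson isomorphisms between fibers which, together with their inverses, multiply degrees by at most $D_1$ are parametrized by a scheme $\mathcal{I}$ of finite type over $\Lambda$. We have shown that, for almost all $i$, an irreducible subset of $\mathcal{I}_{k_i}$ contains $\varphi$ and a point over $c$. If each irreducible component of $\mathcal{I}_\C$ missed either $\varphi$ or the fiber over $c$, the same would hold for its reductions for almost all $i$. These reductions cover $\mathcal{I}_{k_i}$, a contradiction. So some component of $\mathcal{I}_\C$ gives the required family.
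\end{proof}

\begin{thm}\label{thm:main}
Let $X$ and $X'$ be conical symplectic varieties admitting projective symplectic resolutions, and let $b\in B$, $b'\in B'$. Then $X_b$ and $X'_{b'}$ are isomorphic as Poisson varieties if and only if there is a Poisson isomorphism $\varphi_0:X\to X'$ with $(\varphi_0)_*b=b'$.
\end{thm}

\begin{proof}
Given $\varphi:X_b\to X'_{b'}$, apply Theorem \ref{thm:transport} with $c=0$. By Lemma \ref{lem:family}, a member over $0$ is an isomorphism $\varphi_0:X\to X'$ with $(\varphi_0)_*b=b'$. Conversely, given $\varphi_0$, apply Theorem \ref{thm:transport} to $\varphi_0$ with $c=b$. By the same lemma, a member over $b$ is an isomorphism $X_b\to X'_{b'}$.
\end{proof}

\begin{rem}\label{rem:sharp}
The symplectic structure is essential. The smooth surfaces $xy=f(z)$ with $\deg f=l+1$ are torsors under the additive group over the line with $l+1$ origins. By Danielewski's fiber product argument they become isomorphic after multiplication by $\C$. So all Milnor fibers of $\mathbf{A}_l\times\C^2$ are isomorphic as varieties, whatever their periods. Also, $\C^3$ with its volume form degenerates both to itself and, as the hypersurface $xy+z^2+u=0$, to the cone $\mathbf{A}_1\times\C$. We do not know whether the assumption on resolutions can be removed.
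\end{rem}

\section{Milnor fibers of nilpotent cones and Slodowy slices}\label{5}

In this section we give some consequences of Theorem \ref{thm:main}. In the first one no resolution is assumed to exist.

\begin{cor}
Let $U$ be a smooth affine symplectic variety. Suppose that $\C[U]$ has two filtrations which make it a filtered Poisson deformation of conical symplectic varieties $X$ and $X'$. Then $X\cong X'$ as Poisson varieties.
\end{cor}

\begin{proof}
A conical symplectic variety which is smoothed by a Poisson deformation has a projective symplectic resolution \cite[Cor. 5.6]{N2}. By Theorem \ref{thm:Nam} we have $X_b\cong U\cong X'_{b'}$ for some $b$ and $b'$, and Theorem \ref{thm:main} applies.
\end{proof}

Let $\g$ be a semisimple Lie algebra with flag variety $\mathcal{B}$. The adjoint quotient $\pi:\g^*\to\h/W$, where $\h=H^2(\mathcal{B},\C)$, is the universal Poisson deformation of the nilpotent cone $\mathcal{N}$ (cf. \cite{N3,Lo2}). Its smooth fibers are the regular semisimple coadjoint orbits.

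\begin{cor}
Let $\g$ and $\g'$ be semisimple Lie algebras. Two fibers $\pi^{-1}(b)\subset\g^*$ and $\pi'^{-1}(b')\subset\g'^*$ are isomorphic as Poisson varieties if and only if an isomorphism of Lie algebras carries one to the other.
\end{cor}

\begin{proof}
If the fibers are isomorphic, there is a Poisson isomorphism $\varphi_0:\mathcal{N}\to\mathcal{N}'$ with $(\varphi_0)_*b=b'$. It preserves the origin, which is the only 0-dimensional leaf. The Springer resolution is the only projective symplectic resolution of $\mathcal{N}$ \cite{Fu}. So $\varphi_0$ induces an isomorphism $\mathcal{B}\cong\mathcal{B}'$ of central fibers, whose action on $H^2$ gives $(\varphi_0)_*$. Every isomorphism of full flag varieties comes from an isomorphism of Lie algebras \cite{De}. The converse is clear.
\end{proof}

Finally we return to the singularities studied in \cite{Y}. Let $\mathcal{S}_x$ be the Slodowy slice at a non-regular nilpotent element $x\in\g\cong\g^*$.

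\begin{cor}
Let $X$ be a conical symplectic variety admitting a projective symplectic resolution. If some fiber $X_b$ is Poisson isomorphic to some fiber of $\pi|_{\mathcal{S}_x}$, then $X\cong\mathcal{S}_x\cap\mathcal{N}$. In particular, suppose that $\g$ is of type $\mathbf{A}_n\,(n\ge3)$, $\mathbf{D}_n$ or $\mathbf{E}_n$ and that $x$ is sub-subregular. Then the germ of $X$ at the vertex is that of $\mathrm{Hilb}^2(\Gamma)$ at a 0-dimensional symplectic leaf, where $\Gamma$ is the ADE surface of the same type.
\end{cor}

\begin{proof}
With the Kazhdan grading, $\mathcal{S}_x\cap\mathcal{N}$ is a conical symplectic variety, and the Springer resolution restricts to a symplectic resolution of it. The fibers of $\pi|_{\mathcal{S}_x}$ are filtered Poisson deformations of it. So the first claim follows from Theorem \ref{thm:main}. The second follows from the identification of these slices with the germs of Hilbert squares in \cite[\S4]{Y}.
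\end{proof}

\end{document}
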